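\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\me}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\tp}{\intercal}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\ul}{\underline}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{Tr}
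\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{The Thouless relation and the GOE--GUE crossover\\ for random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random band matrices of band width $W$ on the torus $(\Z/L\Z)^d$, with general entries satisfying $\E H_{xy}^2=\sigma\,\E|H_{xy}|^2$, in the presence of a magnetic flux. We assume $W\ge L^{1/2+\tau}$, which for $d=1$ is the whole delocalized regime up to the factor $L^\tau$. We prove the Thouless relation in distribution: the curvature of a bulk eigenvalue with respect to the flux, divided by twice the Thouless energy, converges to the Zakrzewski--Delande law. We show that the joint local statistics at several fluxes are universal, as predicted by Simons and Altshuler. Finally, we identify the fixed-energy local statistics throughout the transition from GOE to GUE. They are those of Pandey and Mehta, with an explicit parameter.
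\end{abstract}

\section{Introduction}

Our model is the following random Hamiltonian on the discrete torus $\T=(\Z/L\Z)^d$, which has $N=L^d$ sites. A difference $x-y$ of sites is always represented in $(-L/2,L/2]^d$.

\begin{definition}[Band matrix with flux]\label{def:band}
Fix $d\ge1$, a small $\tau>0$, and a smooth even function $s_0:[-1,1]^d\to[0,\infty)$ with $s_0(0)>0$. Let $W$ be an integer with $L^{1/2+\tau}\le W<L/2$. Let $s$ be the probability distribution on $\Z^d$ that is proportional to $s_0(x/W)$ on $[-W,W]^d$ and vanishes elsewhere. A \emph{band matrix} is a Hermitian matrix $H=(H_{xy})_{x,y\in\T}$ with the following properties.
\begin{enumerate}
\item The entries are centered, and independent up to the Hermitian symmetry.
\item For $x\ne y$ we have $\E|H_{xy}|^2=s(x-y)$ and $\E H_{xy}^2=\sigma s(x-y)$, where $\sigma\in[-1+\tau,1]$.
\item For every $n$ there is a constant $C_n$ such that $\E|H_{xy}|^n\le C_nW^{-dn/2}$ for all $x,y$.
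\end{enumerate}
For a \emph{flux} $\phi\in\R^d$ we put
\[
H(\phi)_{xy}:=\me^{\ii\phi\cdot(x-y)/L}H_{xy}.
\]
\end{definition}

For $d=1$ this describes a disordered ring threaded by an Aharonov--Bohm flux. For $d=1$, $L=2W+1$, $s_0=1$ and $\phi=0$ it is a Wigner matrix of mixed symmetry class. He \cite{He} proved that the linear statistics of such a Wigner matrix on a mesoscopic scale $\eta\gg1/N$ pass from GOE to GUE behaviour at $1-\sigma\sim\eta$. In a conductor the time-reversal symmetry is broken by a flux, and the physical question is how individual eigenvalues respond to it. There are three classical predictions.

The first is the \emph{Thouless relation}. Edwards and Thouless \cite{ET} argued that the conductance $g$ of a sample can be read off from its spectrum: in units of the level spacing, the curvature $\partial_\phi^2\lambda$ of an eigenvalue should be of size $g$. This idea underlies the scaling theory of localization \cite{AALR}. The law of the curvature was conjectured by Zakrzewski and Delande \cite{ZD} and computed for the Gaussian ensembles by von Oppen \cite{vO}. For a diffusive ring, Fyodorov and Sommers \cite{FS} derived this law, and the constant in the Thouless relation, from the supersymmetric sigma model. See \cite{BHMM} for a numerical study and \cite{AM} for the analogous relation for level velocities. The second prediction, by Simons and Altshuler \cite{SA}, is that the joint motion of the levels is universal once the flux is measured in units of $g^{-1/2}$. The third \cite{DM,AIE} is that a flux of this order produces the crossover statistics that Pandey and Mehta \cite{PM} found in the Gaussian mean-field model.

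We prove these three predictions for the matrices of Definition \ref{def:band}; see Theorems \ref{thm:thouless}--\ref{thm:cross}. To our knowledge, none of them had been proved for a model with diffusive transport.

The closest rigorous result is that of Eisley and Zhang \cite{EZ}. They prove universality of the Pandey--Mehta gap distribution, and of its edge analogue, for the sum of a real generalized Wigner matrix and a small independent complex Wigner matrix. Counting statistics of the Gaussian crossover are studied in \cite{Cam}. These are mean-field models. For Wigner matrices, Theorem \ref{thm:cross} gives convergence at a fixed energy, and does not require the perturbation to be independent of the real part.

For band matrices in $d=1$, delocalization and Wigner--Dyson statistics for $W\ge L^{1/2+\tau}$ were proved by Yau and Yin \cite{YY} in the complex Gaussian case, and by Erd\H{o}s and Riabov \cite{ER} for general entries in both pure symmetry classes. For $d=2$ see \cite{DYYY}. For $d=1$ and $W\ll L^{1/2}$, localization and Poisson statistics are studied in \cite{Dro,FZ}. Mesoscopic statistics of band matrices are treated in \cite{EK}.

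Our proof starts from an observation of \cite{He}: when $\sigma$ is close to $1$, one should apply the cumulant expansion \cite{KKP} to $H-H^\tp$ rather than to $H$. We apply it to all the \emph{currents} $Ae_k-e_kB$, where $e_k$ is multiplication by a plane wave, and $A,B$ are two of the matrices $H(\phi)$, $H(\phi)^\tp$. Each term of the expansion then carries two small factors, which compensate for the instability of the self-consistent equation. The cancellation is of the same nature as the sum-zero property in \cite{YYY}. We combine it with an expansion in Fourier modes, as in He and Marcozzi \cite{HM}, and with Hilbert--Schmidt bounds on products of resolvents, as in Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}. This gives a short proof of the resolvent estimates that we need, down to $W=L^{1/2+\tau}$, which uses no flow and no earlier result on band matrices. The one substantial external input is the characterization of the sine processes by loop equations, due to Bourgade and Huang \cite{BH}.

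Section \ref{sec:results} states the results. Section \ref{sec:prelim} collects the tools, and Section \ref{sec:outline} explains the strategy. Section \ref{sec:main} proves the theorems assuming Proposition \ref{prop:key}, which is proved in Section \ref{sec:key}. The appendices construct the limiting process and compute its curvature law.

\subsection*{Conventions}
Limits are taken as $L\to\infty$. The parameters $W,\sigma,\phi$, the energy $E$ and the laws of the entries may depend on $L$. The letters $c,C$ denote positive constants. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-n})$ for every fixed $n$.

\section{Results}\label{sec:results}

Let $E\in[-2+\tau,2-\tau]$. The density of states and the mean level spacing at $E$ are
\[
\varrho:=\frac1{2\pi}\sqrt{4-E^2},\qquad \Delta:=\frac1{N\varrho}.
\]
For a Hermitian matrix $A$ with eigenvalues $\lambda_j$ we write
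\[
\Pi_A:=\sum_j\delta_{(\lambda_j-E)/\Delta},\qquad \Pi_Af:=\int f\,\dd\Pi_A.
\]
Point processes carry the vague topology, and $\mathrm{Sine}_\beta$ is normalized to have unit intensity. The diffusion constant, the Thouless energy and the conductance in the direction $\bn=(1,0,\dots,0)$ are
\begin{equation}\label{eq:D}
D:=\pi\varrho\sum_xs(x)x_1^2,\qquad E_c:=\frac D{L^2},\qquad g:=\frac{2\pi E_c}\Delta\asymp W^2L^{d-2}.
\end{equation}

Adding an element of $\pi\Z^d$ to $\phi$ amounts to conjugating by a diagonal unitary matrix and changing the signs of some entries of $H$. We therefore assume $\phi\in[-\pi/2,\pi/2]^d$ without loss of generality. With $\hat s(p):=\sum_xs(x)\me^{-\ii p\cdot x}$, we measure the breaking of time reversal by
\begin{equation}\label{eq:Lambda}
\Lambda:=\frac{N\varrho^2}2\big(1-\sigma\hat s(2\phi/L)\big)\asymp N(1-\sigma)+g|\phi|^2.
\end{equation}
The first two theorems concern the following two cases.
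\begin{itemize}
\item[(O)] $\sigma=1$ and $\phi=0$. We set $\beta=1$.
\item[(U)] $\Lambda\ge N^\tau$. We set $\beta=2$.
\end{itemize}

\begin{theorem}[Thouless relation]\label{thm:thouless}
Assume (O) or (U). Let $\lambda_j(t)$ be the eigenvalues of $H(\phi+t\bn)$, labelled so that they are analytic in $t$. Let $F:\R^3\to\R$ be bounded, continuous, and compactly supported in its first argument. Then
\begin{equation}\label{eq:thouless}
\E\sum_jF\bigg(\frac{\lambda_j(0)-E}\Delta,\ \frac{\lambda_j'(0)}{\sqrt{\Delta E_c/\pi}},\ \frac{\lambda_j''(0)}{2E_c}\bigg)\longrightarrow\int_\R\E F(x,\mathsf v_\beta,\mathsf k_\beta)\,\dd x.
\end{equation}
Here $\mathsf v_1=0$, the variable $\mathsf v_2$ is standard Gaussian, and $\mathsf k_\beta$ is independent of $\mathsf v_\beta$ with density
\[
\frac1{2(1+k^2)^{3/2}}\quad(\beta=1),\qquad\qquad\frac2{\pi(1+k^2)^2}\quad(\beta=2).
\]
Moreover, the sum in \eqref{eq:thouless} converges in distribution to a limit that depends only on $F$ and $\beta$.
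\end{theorem}

In Section \ref{sec:limit} we define an explicit random entire function $\cZ_\beta(w,\theta)$, whose law depends only on $\beta$. Let $\Pi_\beta(\theta)$ be the point process of zeros of $\cZ_\beta(\cdot,\theta)$. In particular $\Pi_\beta(0)$ is $\mathrm{Sine}_\beta$. Put $\phi_*:=\pi\sqrt{2/g}$.

\begin{theorem}[Parametric universality]\label{thm:param}
Assume (O) or (U). For fixed $\theta_1,\dots,\theta_r\in\R$,
\[
\big(\Pi_{H(\phi+\theta_i\phi_*\bn)}\big)_{i=1}^r\overset d\longrightarrow\big(\Pi_\beta(\theta_i)\big)_{i=1}^r.
\]
\end{theorem}

\begin{theorem}[Crossover]\label{thm:cross}
Let $\sigma$ and $\phi$ be such that $\Lambda\to\Lambda_*\in[0,\infty]$. Then $\Pi_{H(\phi)}$ converges in distribution to $\Pi_1(\sqrt{\Lambda_*})$ if $\Lambda_*<\infty$, and to $\mathrm{Sine}_2$ if $\Lambda_*=\infty$.
\end{theorem}

\begin{remark}
The ensemble of Pandey and Mehta is the Gaussian case of Definition \ref{def:band} with $d=1$, $L=2W+1$, $s_0=1$ and $\phi=0$. Hence $\Pi_1(\sqrt{\Lambda_*})$ is its bulk limit, whose correlation functions are computed in \cite{PM}.
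\end{remark}

\begin{remark}
The names in \eqref{eq:D} are justified by Proposition \ref{prop:key}. Let $G=(H(\phi)-E-\ii\eta)^{-1}$ with $N^{-1+c}\le\eta\ll1$, and let $k\in\frac{2\pi}L\Z$ satisfy $W|k|\ll1$. The proposition gives the diffusion pole
\[
\frac1N\sum_{x,y}\me^{\ii k(y_1-x_1)}|G_{xy}|^2=\frac{2\pi\varrho+o(1)}{2\eta+Dk^2}
\]
with overwhelming probability. By the Einstein relation, $g=2\pi\varrho DL^{d-2}$ is the conductance in units of $e^2/h$. Since $\E|\mathsf k_1|=1$, the limit law in case (O) has mean absolute curvature $\langle|\lambda''|\rangle=2E_c$, that is,
\[
g=\pi\langle|\lambda''|\rangle/\Delta .
\]
This is the relation of \cite{FS,BHMM}, with the same constant.
\end{remark}

\begin{remark}
Theorem \ref{thm:thouless} gives convergence of the law of the curvature. We do not prove convergence of its first absolute moment. For $d=1$ our condition on $W$ says $g\ge cL^{2\tau}$, which is essentially the whole metallic regime $g\gg1$. For $d\ge2$ the results should hold for much smaller $W$, but our proof does not give this.
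\end{remark}

\section{Preliminaries}\label{sec:prelim}

We write $M:=W^d$ and $\ul Y:=N^{-1}\tr Y$. The Stieltjes transform of the semicircle law is $m(z)$. It satisfies $1+zm+m^2=0$ and $|m|\le1$. The momenta $k,q$ range over $\frac{2\pi}L\T$, and $e_k:=\diag(\me^{\ii k\cdot x})$. Matrix units are denoted by $|x\rangle\langle y|$.

Throughout, $\kappa\in(0,\tau]$ is a small constant, and
\[
K:=N^{\kappa^2},\qquad\eta\in[N^{-1+\kappa},N],\qquad\delta:=\frac1{\sqrt{N\eta}}+\frac{\sqrt N}M\le2N^{-\kappa/2}.
\]
We write $x\lesssim y$ if $x=O(K^Cy)$ with an exponent $C$ that does not depend on $\kappa$.

Let $\|p\|$ be the distance from $p\in\R^d$ to $2\pi\Z^d$, and similarly for the coordinates of $p$. Put
\[
\omega(p):=\min\{1,W\|p\|\},\qquad\psi(p):=\prod_{j=1}^d(1+W\|p_j\|)^{-1}.
\]
Then
\begin{equation}\label{eq:shat}
1-\hat s\asymp\omega^2,\qquad\hat s\ge-1+c,\qquad|\nabla^n\hat s|\le C_nW^n\psi\quad(n\ge0),\qquad|\nabla\hat s|\le CW\omega\psi.
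\end{equation}
The first two bounds hold because $s\le C/M$ everywhere and $s\ge c/M$ on $[-cW,cW]^d$. The third follows by summation by parts in each coordinate. The fourth follows from the third and $\nabla\hat s(0)=0$.

\subsection{Admissible matrices}
Let $\Xi_+$ be a GOE matrix and let $\Xi_-$ be $\ii$ times a real antisymmetric Gaussian matrix. Both have off-diagonal variance $1/N$, and $H,\Xi_+,\Xi_-$ are independent. Our interpolations stay within the following class.

\begin{definition}\label{def:adm}
Let $\phi_A\in[-2,2]^d$, $\nu_A\in[-1,1]$ and $\mu_A=(\mu_A^+,\mu_A^-)\in\R^2$ satisfy
\[
N(1-\sigma)(1-\nu_A^2)+|\mu_A|^2\le N^{o(1)}.
\]
The \emph{admissible matrix} with parameters $(\phi_A,\nu_A,\mu_A)$ is
\[
A_{xy}:=a_A\me^{\ii\phi_A\cdot(x-y)/L}(\re H_{xy}+\ii\nu_A\im H_{xy})+N^{-1/2}(\mu_A^+\Xi_++\mu_A^-\Xi_-)_{xy}.
\]
Here $a_A>0$ is defined by $a_A^2\sigma_{AA}+|\mu_A|^2/N=1$, where $\sigma_{AB}:=\frac{1+\sigma}2+\frac{1-\sigma}2\nu_A\nu_B$. We also put
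\[
J^A:=\frac L{W\sqrt N}\,\bn\cdot\nabla_{\phi_A}A,\qquad G^A(z):=(A-z)^{-1}.
\]
The transpose $A^\tp$ is admissible with parameters $(-\phi_A,-\nu_A,(\mu_A^+,-\mu_A^-))$, and $(J^A)^\tp=-J^{A^\tp}$. A \emph{family} $\cF$ is a collection of boundedly many admissible matrices that is closed under transposition.
\end{definition}

Once the sequence $N^{o(1)}$ is fixed, all estimates below are uniform in the parameters. For admissible $A,B$ define
\begin{gather*}
q^{AB}:=q-\frac{\phi_A-\phi_B}L,\qquad\ell_{AB}:=\tfrac12\sqrt{1-\sigma}\,|\nu_A-\nu_B|,\\
t^{AB}(q):=a_Aa_B\sigma_{AB}\,\hat s(q^{AB})+\frac{\mu_A\cdot\mu_B}N\mathbf 1_{q=0},\qquad
\rho^{AB}_q:=\sqrt{\eta\wedge1}+\ell_{AB}+\omega(q^{AB}).
\end{gather*}
Thus $\E A_{xy}B_{yx}=N^{-1}\sum_qt^{AB}(q)\me^{\ii q\cdot(x-y)}$ for $x\ne y$, and $t^{AA}(0)=1$. Directly from the definitions,
\begin{equation}\label{eq:rhosym}
\rho_q^{AB}=\rho_{-q}^{BA}=\rho_q^{B^\tp A^\tp},\qquad\rho_k^{AB}\le\rho_q^{AX}+\rho_{k-q}^{XB},\qquad N^{-1/2}\le\rho_q^{AB}\le C.
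\end{equation}
Since $a_Aa_B\sigma_{AB}=1-\ell_{AB}^2+O(K/N)$ and $\psi(q^{AB})\asymp\psi(q)$, we also have
\begin{equation}\label{eq:tapprox}
t^{AB}(q)=(1-\ell_{AB}^2)\hat s(q^{AB})+O(K\psi(q)/N).
\end{equation}

\begin{lemma}\label{lem:rho}
Let $A,B$ be admissible, $t=t^{AB}(k)$ and $\rho=\rho^{AB}_k$.
\begin{enumerate}
\item[(i)] We have $-1+c\le t\le1$ and $1-t+\eta\wedge1\asymp\rho^2$.
\item[(ii)] Uniformly in $k$,
\[
\sum_{q\ne0}\frac{\psi(q+k)}{\rho_q^{AB}}\lesssim\frac NM,\qquad\sum_q\frac{\psi(q+k)}{\rho_q^{AB}}\lesssim\sqrt N\,\delta,\qquad\sum_{q\ne0}\frac{\psi(q)}{(\rho_q^{AB})^2}\lesssim\frac{N^2}{M^2}.
\]
\item[(iii)] Let $z,z'$ have real part $E$ and $|\im z|,|\im z'|\ge\eta$. Put $m=m(z)$ and $m'=m(z')$. If $z,z'$ lie in the same half-plane, then $|1-tmm'|\ge c$. Otherwise
\begin{equation}\label{eq:stab}
z-z'+(1-t)(m-m')=(m-m')\Big(\frac1{mm'}-t\Big)
\end{equation}
has modulus at least $c\rho^2$. In both cases $\Theta:=mm'/(1-tmm')$ satisfies $|\Theta|\le C\rho^{-2}$.
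\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bound $t\le1$ follows from Cauchy--Schwarz and the definition of $a_A,a_B$. The rest follows from \eqref{eq:shat}, \eqref{eq:tapprox} and $\ell_{AB}^2\le2-\tau$.

(ii) Since $|\phi_A-\phi_B|_\infty\le4<2\pi$, we have $\rho_q^{AB}\ge c\,\omega(q)$. For $q\neq0$ we have $\omega(q)\ge W/L\ge M/N$. It remains to note that $\sum_q\psi(q)$ and $\sum_{0<\omega(q)<1}\omega(q)^{-1}$ are both $O((N/M)\log^dL)$.

(iii) Suppose that $z,z'$ lie in the same half-plane and $tmm'$ is close to $1$. Then $t$, $|m|$ and $|m'|$ are close to $1$, so $\im z$ and $\im z'$ are small. Hence $mm'$ is close to $m(E\pm\ii0)^2$, which is bounded away from $1$. This is a contradiction. The identity \eqref{eq:stab} follows from $z=-m-1/m$. For opposite half-planes, the imaginary part of its left side has modulus at least $|\im z|+(1-t)|\im m|$. This is at least $c(\eta+1-t)$, because $|\im z|+|\im m|\ge c$.
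\end{proof}

\subsection{Cumulant expansion}
For an edge $e=\{x,y\}$, where $x=y$ is allowed, let $\xi_e$ be the real vector formed by $\re H_{xy}$, $\im H_{xy}$, $(\Xi_+)_{xy}$ and $\im(\Xi_-)_{xy}$, for some orientation of $e$. We omit the first two components outside the band, and the imaginary parts when $x=y$. The $\xi_e$ are independent, and
\[
\|\xi_e\|_{L^n}\le C_n\bar s_e^{1/2},\qquad\bar s_{xy}:=M^{-1}\mathbf 1_{|x-y|_\infty\le W}+N^{-1}.
\]
Changing the signs of a deterministic set of the $\xi_e$ preserves all our assumptions. For a nonnegative function of $\xi$, we denote by $\E^*$ the maximum of its expectation over all such sign changes.

Let $\tilde\xi$ be an independent centered Gaussian vector with the same covariance as $\xi$, except that $\tilde H_{xx}$ has variance $(1+\sigma)s(0)$. We write $\tilde\E$ for the expectation over $\tilde\xi$, and $\tilde\partial:=\tilde\xi\cdot\nabla_\xi$. A matrix $V$ is \emph{linear} if each entry $V_{xy}$ is a linear function of $\xi_{\{x,y\}}$. In that case we put $\tilde V:=\tilde\partial V=V(\tilde\xi)$.

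A matrix-valued function $Y(\xi)$ is \emph{covariant} if, for every $x$, reversing the signs of all $\xi_{\{x,y\}}$ with $y\ne x$ conjugates $Y$ by $1-2|x\rangle\langle x|$. Products of the matrices $G^A$, $J^A$ and deterministic diagonal matrices are covariant. They remain so after multiplication by any function of traces of such products.

\begin{lemma}\label{lem:cum}
Let $\cJ$ be linear, with $\|\cJ_{xy}\|_{L^2}+\|\tilde\cJ_{xy}\|_{L^2}\le r_x\bar s_{xy}^{1/2}$. Let $Y$ be covariant. Suppose that the entries of $Y$ and their partial derivatives up to order five are bounded by a function $\Psi$, and that
\[
\Psi(\xi')\le(1+\sqrt M|\xi'-\xi|)^n\Psi(\xi)
\]
whenever $\xi$ and $\xi'$ differ on a single edge. Then
\[
\big|\E\tr(\cJ Y)-\E\tilde\E\tr(\tilde\cJ\,\tilde\partial Y)\big|\le\frac{C_n}M\Big(\sum_xr_x\Big)\E^*\Psi.
\]
\end{lemma}

\begin{proof}
By independence, the assumption on $\Psi$ implies that setting one $\xi_e$ to zero changes $\E\Psi$ by at most a constant factor. Fix $e=\{x,y\}$. Taylor expansion of $Y_{yx}$, $\nabla_eY_{yx}$ and $\nabla_e^2Y_{yx}$ around $\xi_e=0$, together with Cauchy--Schwarz, gives
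\[
\E\,\cJ_{xy}Y_{yx}=\E[\cJ_{xy}\xi_e]\cdot\E\nabla_eY_{yx}+\tfrac12\E[\cJ_{xy}\xi_e^{\otimes2}]\cdot\E\nabla_e^2Y_{yx}+O(r_x\bar s_e^2\,\E\Psi).
\]
If $x=y$, then each term here is $O(r_xM^{-1}\E\Psi)$, and so is $\E\tilde\E\,\tilde\cJ_{xx}\tilde\partial Y_{xx}$.

Let $x\ne y$. The first term on the right equals $\E\tilde\E\,\tilde\cJ_{xy}\tilde\partial Y_{yx}$. By covariance, $\nabla_e^2Y_{yx}$ changes sign when all edges $e'=\{x,y'\}$ with $y'\ne x$ are reversed. Reverse them one at a time. Since $\xi_{e'}$ and $-\xi_{e'}$ have the same first two moments, each step changes $\E\nabla_e^2Y_{yx}$ by $O(\bar s_{e'}^{3/2}\E^*\Psi)$. As $\sum_{y'}\bar s_{xy'}^{3/2}\le CM^{-1/2}$, we get $\E\nabla_e^2Y_{yx}=O(M^{-1/2}\E^*\Psi)$. The last two terms are therefore $O(r_x\bar s_e^{3/2}M^{-1/2}\E^*\Psi)$. Now sum over $x$ and $y$.
\end{proof}

For all pairs $\cJ,V$ of linear matrices that we meet, there is a momentum $k$ such that
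\begin{equation}\label{eq:symbol}
\tilde\E\,\tilde\cJ_{xy}\tilde V_{x'y'}=\frac1N\sum_q\me^{\ii q\cdot x+\ii(k-q)\cdot y}\big(v^V(q)\delta_{xy'}\delta_{yx'}+v^{V^\tp}(q)\delta_{xx'}\delta_{yy'}\big).
\end{equation}
We call the functions $v^V$ the \emph{symbols} of $\cJ$. For admissible $A,B,X$, the matrix $\cJ=Ae_k$ has $v^X(q)=t^{AX}(q)$, and $\cJ=e_kB$ has $v^X(q)=t^{BX}(q-k)$. The variance of $\tilde H_{xx}$ was chosen to make this exact also for $x=y$. All other symbols are obtained by linearity and by differentiating in the parameters. For matrices $U,U'$ that do not depend on $\tilde\xi$, \eqref{eq:symbol} gives
\begin{align}
\tilde\E\tr(\tilde\cJ U\tilde VU')&=\frac1N\sum_q\Big(v^V(q)\tr(e_{k-q}U)\tr(U'e_q)+v^{V^\tp}(q)\tr(e_qU^\tp e_{k-q}U')\Big),\label{eq:C1}\\
\tilde\E\tr(\tilde\cJ U')\tr(\tilde VU)&=\frac1N\sum_q\Big(v^V(q)\tr(e_qUe_{k-q}U')+v^{V^\tp}(q)\tr(e_qU^\tp e_{k-q}U')\Big).\label{eq:C2}
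\end{align}

\subsection{The limiting objects}\label{sec:limit}
A Nevanlinna function is \emph{particle-generated} if it has the form
\[
S(w)=b_0+b_1w+\sum_j\Big(\frac1{x_j-w}-\frac{x_j}{1+x_j^2}\Big),\qquad b_0,x_j\in\R,\quad b_1\ge0.
\]
This class is closed under locally uniform convergence on $\C\setminus\R$, and such convergence implies vague convergence of the poles. The sets $\{|S(\ii)|\le C\}$ are compact. The next result is stated in our normalization.

\begin{theorem}[{\cite[Theorem 1.5]{BH}}]\label{thm:BH}
Let $\beta\in\{1,2\}$, and let $S$ be a random particle-generated Nevanlinna function whose values have moments of all orders. Suppose that for all $n\ge0$ and $w,w_1,\dots,w_n\in\C\setminus\R$,
\[
\E\Big[\Big(S(w)^2+\pi^2+\frac{2-\beta}\beta S'(w)\Big)\prod_jS(w_j)+\frac2\beta\sum_j\partial_{w_j}\frac{S(w)-S(w_j)}{w-w_j}\prod_{l\ne j}S(w_l)\Big]=0.
\]
Then the poles of $S$ form the $\mathrm{Sine}_\beta$ process.
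\end{theorem}

We call a random particle-generated $S$ \emph{balanced} if $\E|S(\ii y)-\ii\pi|^2\le Cy^{-2}$ for $y\ge1$. In that case $S(\ii2^n)\to\ii\pi$ almost surely. Hence $b_1=0$, there are infinitely many poles, and the poles determine $S$. We denote by $S_\beta$ the balanced function whose poles form $\mathrm{Sine}_\beta$. Its existence is shown in Appendix \ref{app:curv}.

Let $\Gamma=(\Gamma_{jl})_{j,l\ge1}$ be a Hermitian matrix with independent centered Gaussian entries and $\E|\Gamma_{jl}|^2=1$ for $j\ne l$. For $\beta=1$ it is purely imaginary, and for $\beta=2$ it is an infinite GUE matrix. For a finite set $I$, expand $\det(\Gamma_{jl})_{j,l\in I}$ over permutations, and replace the factor $|\Gamma_{jl}|^2$ of each $2$-cycle by $|\Gamma_{jl}|^2-1$. Call the result $\mathcal D_I$.

Given a particle-generated $S$ with poles $x_j$, put $\alpha_j:=(x_j-\ii)^{-1}$ and define
\begin{gather}
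\zeta_I(\ii+v):=\me^{-vS(\ii)}\prod_{j\in I}\alpha_j\me^{v\alpha_j}\prod_{j\notin I}(1-v\alpha_j)\me^{v\alpha_j},\nonumber\\
\cZ^S(w,\theta):=\sum_I\theta^{|I|}\,\mathcal D_I\,\E_\gamma\zeta_I(w-\ii\theta\gamma),\label{eq:Z}
\end{gather}
where $\gamma$ is a standard real Gaussian variable. We set $\cZ_\beta:=\cZ^{S_\beta}$, with $S_\beta$ independent of $\Gamma$. Up to normalization, $\cZ_\beta(\cdot,0)$ is the stochastic zeta function of \cite{CNN,VV}. The next two lemmas are proved in the appendices.

\begin{lemma}\label{lem:pencil}
Let $S_N(w)=b_N+\sum_{j=1}^N(x_j^{(N)}-w)^{-1}$, with $b_N$ and $x_j^{(N)}$ real and deterministic. Suppose that $S_N\to S$ locally uniformly, where $S$ has $b_1=0$ and infinitely many poles $x_j$, all distinct. Label the points so that $x_j^{(N)}\to x_j$ for each $j$.
\begin{enumerate}
\item[(i)] The zeros of $\cZ^{S_N}(\cdot,\theta)$ are the eigenvalues of $\diag(x^{(N)})+\theta(\Gamma_{jl})_{j,l\le N}-\theta^2b_N$.
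\item[(ii)] The series \eqref{eq:Z} defines a random entire function, and $\cZ^{S_N}\to\cZ^S$ locally uniformly on $\C^2$, in probability.
\item[(iii)] For each real $\theta$, almost surely $\cZ^S(\cdot,\theta)\not\equiv0$.
\end{enumerate}
\end{lemma}

By Hurwitz's theorem, the eigenvalues in (i) converge in probability to the zeros of $\cZ^S(\cdot,\theta)$. Each simple zero $x_j$ of $\cZ^S(\cdot,0)$ continues to an analytic branch $x_j(\theta)$. The corresponding eigenvalue branches converge to it uniformly in a complex neighbourhood of $\theta=0$.

\begin{lemma}\label{lem:curv}
Let $x_j(\theta)$ be the branches of zeros of $\cZ_\beta$. For $F$ as in Theorem \ref{thm:thouless},
\[
\E\sum_jF\Big(x_j(0),x_j'(0),\frac{x_j''(0)}{2\pi}\Big)=\int_\R\E F(x,\mathsf v_\beta,\mathsf k_\beta)\,\dd x.
\]
\end{lemma}

\section{Outline of the proof}\label{sec:outline}

The main estimate concerns $\cL=\ul{G^A(z)e_kG^B(z')e_{-k}}$, which should be close to $\Theta$. When $z,z'$ lie in opposite half-planes, the self-consistent equation for $\cL$ has a small coefficient, of size $\rho^2=(\rho_k^{AB})^2$. We derive this equation from the identity
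\begin{equation}\label{eq:ward}
\ul{G^A(Ae_k-e_kB)G^Be_{-k}}=\ul{G^B}-\ul{G^A}+(z-z')\cL .
\end{equation}
The case $B=A^\tp$, $k=0$ is the identity used in \cite{He}. By \eqref{eq:C1} and \eqref{eq:C2}, expanding the current $Ae_k-e_kB$ replaces it by two plane waves $e_q$ and $e_{k-q}$, with the coefficient $t^{AX}(q)-t^{BX}(q-k)$. The function $1-t$ behaves like a squared distance. The coefficient is therefore of size $\rho(\rho_1+\rho_2)$, where $\rho_1=\rho_q^{AX}$ and $\rho_2=\rho_{k-q}^{XB}$.

On the other hand, if $\cL=O(\rho^{-2})$ for all modes, then the Schwarz inequality shows that the plane wave $e_q$ costs at most $\sqrt N/\rho_1$ in a trace of any length. The errors in \eqref{eq:ward} are thus bounded by $N^{-1/2}\sum_q\psi(q)/\rho_1\lesssim\delta$. This is small when $N\eta\gg1$ and $W\gg\sqrt L$, so the estimate for $\cL$ improves itself, with no hierarchy of equations for longer products.

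The same bounds show that, along a slowly varying path of admissible matrices, only the zero modes $t^{AB}(0)$ affect the local statistics. We can therefore switch off a flux of order $\phi_*$ while switching on an independent Gaussian matrix of norm $O(N^{-1/2})$, as long as the zero modes stay fixed. This is where the diffusion constant enters. The Gaussian perturbation is rotation invariant, so Lemma \ref{lem:pencil} applies in the eigenbasis of the unperturbed matrix. The comparison has a polynomially small error, which lets us reach the curvature through finite differences.

\section{Proof of the main results}\label{sec:main}

\subsection{Resolvent estimates}
Let $\cF$ be a family. Let $A,B\in\cF$, and let $z,z'$ belong to
\begin{equation}\label{eq:zset}
\{E\pm\ii2^j\eta:\ j\in\Z,\ 0\le j\le4\log_2N\}.
\end{equation}
Write $G=G^A(z)$ and $G'=G^B(z')$, and let $m,m',\Theta$ be as in Lemma \ref{lem:rho}. We denote by $(T_i)$ the list consisting of $T_0:=N^{-4}|\xi|^2$ and of all the quantities
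\begin{align}
&G_{xx}-m,\label{eq:T1}\\
&N^{-1/2}\rho_k^{AA}\tr(G-m)e_k,\label{eq:T2}\\
&(\rho_k^{AB})^2\big(\ul{Ge_kG'e_{-k}}-\Theta\big),\label{eq:T3}\\
&\tr(GJ^AG'J^A)-\mathsf j_A\,mm'\qquad(\text{for }B=A).\label{eq:T4}
\end{align}
Here $\mathsf j_A:=a_A^2\sigma_{AA}W^{-2}\sum_xs(x)x_1^2\le1$. The list has at most $N^2$ members. Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put
\[
\Phi:=\sum_i|T_i|^{2\lceil\kappa^{-2}\rceil},\qquad\chi:=\chi_0(\Phi).
\]

\begin{proposition}\label{prop:key}
Let $\kappa$ be small enough. Then, uniformly in $\eta\in[N^{-1+\kappa},N]$, we have $\max_i|T_i|\le N^{-\kappa/30}$ with overwhelming probability. In particular, $\Phi\le1/2$ with overwhelming probability.
\end{proposition}

The proof is given in Section \ref{sec:key}. We use the proposition through the following deterministic lemma. Put $R^A:=|A-E-\ii\eta|^{-1/2}$. In a trace
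\begin{equation}\label{eq:word}
\tr\big(G^{A_1}(z_1)Q_1G^{A_2}(z_2)Q_2\cdots G^{A_n}(z_n)Q_n\big)
\end{equation}
we call the matrices $Q_j$ \emph{letters}. A letter $Q$ standing cyclically between $G^A$ and $G^B$ has the \emph{weight}
\[
\|Q\|_{AB}:=\|R^AQR^B\|_\HS.
\]

\begin{lemma}\label{lem:weights}
Let the $z_j$ belong to \eqref{eq:zset}. If $n\ge2$, or if $n=1$ and $Q_1$ has rank one, then \eqref{eq:word} is bounded by the product of the weights of its letters. On the set $\{\xi:\Phi\le2\}$ we have, for $A,B\in\cF$,
\begin{equation}\label{eq:weights}
\big\||x\rangle\langle y|\big\|_{AB}\lesssim1,\qquad\|J^A\|_{AA}\lesssim1,\qquad\|e_k\|_{AB}\lesssim\frac{\sqrt N}{\rho_k^{AB}},\qquad|\tr(G-m)e_k|\le\frac{2\sqrt N}{\rho_k^{AA}}.
\end{equation}
On this set, the partial derivatives in $\xi$ of the $T_i$ and of $\chi$, up to order five, are $\lesssim1$.
\end{lemma}

\begin{proof}
The first claim holds because $G^A(z)=R^AUR^A$ with $\|U\|\le1$.

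If $\Phi\le2$ then $|T_i|\le2$ for all $i$. This gives the last bound in \eqref{eq:weights}. From $T_0\le2$ we get $\|A\|\le CN^2$. For every eigenvalue $\lambda$ of $A$ there is therefore a $j\le4\log_2N$ with $2^j\eta\asymp|\lambda-E|+\eta$, and so
\[
(R^A)^2\le C\sum_j\im G^A(E+\ii2^j\eta).
\]
Insert this into $\|Q\|_{AB}^2=\tr(R^A)^2Q(R^B)^2Q^*$. The other three bounds then follow from \eqref{eq:T1}, \eqref{eq:T4}, \eqref{eq:T3} and $|\Theta|\le C\rho^{-2}$.

Each $T_i$ with $i\neq0$ is, up to an additive constant, a trace \eqref{eq:word} whose letters have weight $\lesssim1$. A derivative in $\xi$ inserts a matrix unit, or replaces $J^A$ by one, with a bounded coefficient. This bounds the derivatives of these $T_i$. Those of $T_0$ are $O(N^{-2})$. Finally, H\"older's inequality gives $\sum_i|T_i|^{2\lceil\kappa^{-2}\rceil-l}\le CK^l$ for $l\le5$, which bounds the derivatives of $\chi$.
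\end{proof}

For the rest of this section we take $\eta=N^{-1+\kappa}$. We shall need spectral parameters $z=E+\Delta w$, with $w$ in a bounded subset of $\C\setminus\R$. For these, $G^A(z)=R^AUR^A$ with $\|U\|\le CN^\kappa/|\im w|$. On $\{\Phi\le2\}$ the scalar letter $\Delta$ has weight
\begin{equation}\label{eq:Deltaweight}
\|\Delta\|_{AB}\lesssim\frac1{\sqrt N\rho_0^{AB}}\le1.
\end{equation}
Comparing $G^A(z)$ with $G^A(E+\ii\eta)$ by the resolvent identity, we find
\[
|\tr G^A(z)e_q|\lesssim\frac{N^{2\kappa}}{|\im w|}\,\frac{\sqrt N}{\rho_q^{AA}}.
\]
This includes $q=0$, since $N=N^{\kappa/2}\sqrt N/\rho_0^{AA}$. We have obtained the following rule.
\begin{itemize}
\item[(R)] On $\{\Phi\le2\}$, the bounds on traces from Lemma \ref{lem:weights} hold for $z_j=E+\Delta w_j$, at the cost of a factor $CN^{2\kappa}/|\im w_j|$ for each resolvent. They also hold for a trace whose only letter is $e_q$.
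\end{itemize}
For $f\in C_c^\infty(\R)$, the Helffer--Sj\"ostrand formula reads
\[
\Pi_Af=\frac1\pi\int\bar\partial\tilde f(w)\tr\big(\Delta G^A(E+\Delta w)\big)\,\dd^2w,
\]
where $\tilde f$ has compact support and $|\bar\partial\tilde f(w)|\le C_n|\im w|^n$ for all $n$. Thus (R) applies to the derivatives of $\Pi_Af$, and the powers of $|\im w|$ are harmless. In the bounds $N^{C\kappa}$ below, $C$ does not depend on $\kappa$.

\subsection{Comparison}

\begin{proposition}\label{prop:comp}
Let $\cF(u)$, $u\in[0,\pi/2]$, be a family whose parameters are smooth in $u$, and denote $\partial_u$ by a dot. Suppose that for all $u$ and all $A,B\in\cF(u)$ the following hold.
\begin{enumerate}
\item[(a)] $|\dot\nu_A|\le1$ and $N(W/L)^2|\dot\phi_A|^2+N(1-\sigma)|\dot\nu_A|+|\dot\mu_A|^2\le N^{o(1)}$.
\item[(b)] Either $|\dot t^{AB}(0)|\le N^{-2+o(1)}$, or $1-t^{AB}(0)\ge cN^{-1+\tau}$.
\end{enumerate}
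Fix $f_1,\dots,f_r\in C_c^\infty(\R)$. Then, for $A_1,\dots,A_r\in\cF(u)$, $\varphi\in C^6(\R^r)$ and large $N$,
\[
\big|\partial_u\E\varphi(\Pi_{A_1}f_1,\dots,\Pi_{A_r}f_r)\big|\le N^{-\tau/4}\|\varphi\|_{C^6}.
\]
\end{proposition}

\begin{proof}
Assume $\|\varphi\|_{C^6}=1$, and regard $\mathcal O=\varphi(\Pi_{A_1}f_1,\dots,\Pi_{A_r}f_r)$ as a function of $r$ matrices. Then $\partial_u\mathcal O=\sum_i\tr\dot A_iY_i$, where
\[
Y_i=-\frac{\partial_i\varphi}\pi\int\bar\partial\tilde f_i(w)\,\Delta\,G^{A_i}(E+\Delta w)^2\,\dd^2w .
\]
By Proposition \ref{prop:key}, we may replace $Y_i$ by $\chi Y_i$ in the expectation, with an error $O(N^{-n})$ for every $n$. By (a) we have $|\dot a_A|\le N^{-1+o(1)}$, and Lemma \ref{lem:cum} applies to $\cJ=\dot A_i$ and $Y=\chi Y_i$ with $r_x=N^{-1/2+o(1)}$. By (R) we may take the constant function $\Psi=N^{C\kappa}$. The error is $O(N^{C\kappa}\sqrt N/M)=O(N^{C\kappa-\tau})$.

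The terms containing $\tilde\partial\chi$ are negligible by Proposition \ref{prop:key}. What remains is the expectation of $\chi$ times
\[
\sum_{i,j}\tilde\E\,\nabla_i\nabla_j\mathcal O\,[\dot{\tilde A}_i,\tilde A_j]=\frac12\sum_{i,j}\tilde\E\Big(\nabla_i\nabla_j\mathcal O\,[\dot{\tilde A}_i,\tilde A_j]+\nabla_i\nabla_j\mathcal O\,[\tilde A_i,\dot{\tilde A}_j]\Big),
\]
where we used the symmetry of the Hessian. The right side is given by \eqref{eq:C1} and \eqref{eq:C2}, with $k=0$ and the symbols $\frac12\dot t^{A_iA_j}$ and $\frac12\dot t^{A_iA_j^\tp}$. By (R), it is bounded by
\[
N^{C\kappa}\max_{A,B}\sum_q\frac{|\dot t^{AB}(q)|}{(\rho_q^{AB})^2}.
\]
Assumption (a) and \eqref{eq:shat} give $|\dot t^{AB}(q)|\lesssim N^{-1/2}\rho_q^{AB}\psi(q)$. By Lemma \ref{lem:rho}(ii), the terms $q\ne0$ contribute $\lesssim\sqrt N/M\le N^{-\tau}$ to the sum. The term $q=0$ is $\lesssim N^{-1}$ in the first case of (b), and $\lesssim N^{-1/2}/\rho_0^{AB}\lesssim N^{-\tau/2}$ in the second. It remains to choose $\kappa$ small.
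\end{proof}

\subsection{Loop equations}
For admissible $A$ put
\[
\cG(w):=\Delta G^A(E+\Delta w),\qquad b:=\frac E{2\varrho},\qquad S_A(w):=b+\tr\cG(w).
\]

\begin{lemma}\label{lem:loop}
Let $A$ be admissible and $t=t^{AA^\tp}(0)$.
\begin{enumerate}
\item[(i)] Fix $w,w_1,\dots,w_n\in\C\setminus\R$ and a polynomial $P=P(S_A(w_1),\dots,S_A(w_n))$. With $\cG=\cG(w)$ and $\cG_j=\cG(w_j)$,
\begin{equation}\label{eq:loop}
\E\Big[\big(S_A(w)^2+\pi^2+t\tr\cG\cG^\tp\big)P+\sum_j\big(\tr\cG\cG_j^2+t\tr\cG(\cG_j^2)^\tp\big)\partial_jP\Big]\longrightarrow0.
\end{equation}
\item[(ii)] All moments of $S_A(w)$ are bounded. The sequence $S_A$ is tight, and its limit points are balanced.
\item[(iii)] If $A$ is a real band matrix, then $S_A\to S_1$ in distribution. If the terms of \eqref{eq:loop} that contain $t$ always tend to zero in expectation, then $S_A\to S_2$ in distribution. This is the case when $1-t\ge N^{-1+c}$.
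\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $z=E+\Delta w$ and $G=G^A(z)$. Apply Lemma \ref{lem:cum} with $\cJ=A/N$ and $Y=\chi PG$. The error is $O(N^{C\kappa}/M)$, and $\tr\cJ G=1+z\ul G$. In \eqref{eq:C1} and \eqref{eq:C2}, the terms $q\ne0$ are bounded by
\[
N^{C\kappa-1}\max_{X\in\{A,A^\tp\}}\sum_{q\ne0}\frac{\psi(q)}{(\rho^{AX}_q)^2}\lesssim N^{C\kappa-2\tau}.
\]
Keep the terms $q=0$, remove $\chi$ by Proposition \ref{prop:key}, and divide by $\varrho^2$. Since $1+E\ul G+\ul G^2=\varrho^2(S_A(w)^2+\pi^2)$, we obtain \eqref{eq:loop} by choosing $\kappa$ small.

(ii) Let $y=\im w>0$, $S=S_A(w)$ and $Q=S^2+\pi^2$. We have $\|\cG\|\le1/y$ and $\|\cG\|_\HS^2\le|S|/y$. Taking $P=Q^{n-1}\bar Q^n$ in \eqref{eq:loop} gives
\[
\E|Q|^{2n}\le C_n\E\big[|Q|^{2n-1}|S|y^{-1}+|Q|^{2n-2}|S|^2y^{-2}\big]+o(1).
\]
By Young's inequality and $|S|^2\le|Q|+\pi^2$, we get $\limsup\E|Q|^{2n}\le C_n(y^{-2n}+y^{-4n})$. Since $\im S\ge0$, we have $|S-\ii\pi|\le|Q|/\pi$, and the claims follow.

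(iii) We have $\tr\cG^2=S_A'(w)$ and $\tr\cG\cG_j^2=\partial_{w_j}\frac{S_A(w)-S_A(w_j)}{w-w_j}$. By (ii) we may pass to a subsequential limit in \eqref{eq:loop}. Theorem \ref{thm:BH} identifies its poles, and a balanced function is determined by its poles. If $1-t\ge N^{-1+c}$, then by (R) and \eqref{eq:Deltaweight} the traces containing a transpose are $O(N^{C\kappa-c})$ with overwhelming probability, for every small $\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:param}}\label{sec:param}
Put $\mathbf m_1:=(0,1)$ and $\mathbf m_2:=(1,1)/\sqrt2$. Let $A^\theta(u)$ be the admissible matrix with parameters
\[
\big(\phi+\theta\phi_*\cos u\;\bn,\ \ 1,\ \ \varrho^{-1}\theta\sin u\;\mathbf m_\beta\big).
\]
Let $\cF(u)$ consist of the $A^{\theta_i}(u)$ and their transposes. By \eqref{eq:D},
\[
\frac{\phi_*^2}{L^2}\sum_xs(x)x_1^2=\frac1{N\varrho^2}.
\]
In particular $\phi_*\to0$ and $\phi_*W/L\asymp N^{-1/2}$, so condition (a) of Proposition \ref{prop:comp} holds. For $A=A^\theta$ and $B=A^{\theta'}$, Taylor expansion gives
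\begin{align*}
t^{AB}(0)&=1-\frac{(\theta^2+\theta'^2)\sin^2u+(\theta-\theta')^2\cos^2u-2\theta\theta'\sin^2u}{2N\varrho^2}+O(N^{-2})\\
&=1-\frac{(\theta-\theta')^2}{2N\varrho^2}+O(N^{-2}),
\end{align*}
and the derivative of the error in $u$ is also $O(N^{-2})$. This proves (b) for these pairs and for their transposes. In case (O) we have $(A^\theta)^\tp=A^{-\theta}$, so the same computation covers all pairs. In case (U), Lemma \ref{lem:rho}(i) shows that the remaining pairs satisfy $1-t^{AB^\tp}(0)\ge c\Lambda/N$. Thus Proposition \ref{prop:comp} allows us to replace $A^{\theta_i}(0)=H(\phi+\theta_i\phi_*\bn)$ by $A^{\theta_i}(\pi/2)$.

Let $x^{(N)}$ be the points of $\Pi_{H(\phi)}$. Pass to an eigenbasis of $H(\phi)$, chosen real in case (O). The law of $\Xi_-$ is orthogonally invariant, and that of $(\Xi_++\Xi_-)/\sqrt2$ is unitarily invariant. Hence, in law and jointly in $\theta$, the matrix $(A^\theta(\pi/2)-E)/\Delta$ becomes
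\begin{equation}\label{eq:ref}
a\diag(x^{(N)})+\theta\Gamma+\frac{(a-1)E}\Delta=a\Big(\diag(x^{(N)})+\frac\theta a\Gamma-\frac{\theta^2}{a^2}b\Big)+O(N^{-1}).
\end{equation}
Here $a=(1-\theta^2/(N\varrho^2))^{1/2}$, the error is a scalar, and $\Gamma$ is independent of $x^{(N)}$. Lemma \ref{lem:loop}(iii) gives $S_{H(\phi)}\to S_\beta$ in distribution. By Skorokhod's theorem we may assume that this holds almost surely, and Lemma \ref{lem:pencil} finishes the proof.\qed

\subsection{Proof of Theorem \ref{thm:thouless}}
For $f\in C_c^\infty(\R)$ let $\mathcal X_f(\theta):=\Pi_Af$, where $A=H(\phi+\theta\phi_*\bn)$. We first show that for every small $\kappa$,
\begin{equation}\label{eq:third}
\sup_{|\theta|\le1}\E|\mathcal X_f'''(\theta)|\le N^{C\kappa}.
\end{equation}
The third derivative is an integral of traces with letters $\Delta$ and $\partial_\theta^lA$, $l=1,2,3$. The letter $\partial_\theta A$ is a bounded multiple of $J^A$. For $l=2,3$, the entries of $N\partial_\theta^lA$ are bounded deterministic multiples of those of $H$. The usual counting of closed paths gives $\E\tr(N\partial^l_\theta A)^{2n}\le C_nN$, so $\|\partial_\theta^lA\|\le N^{-1+\kappa}$ with overwhelming probability. By H\"older's inequality for Schatten norms, $\|\partial_\theta^lA\|_{AA}\le\|\partial_\theta^lA\|\,\|e_0\|_{AA}\lesssim N^\kappa$. Now \eqref{eq:third} follows from (R) and Proposition \ref{prop:key}.

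Let $h:=N^{-\tau/100}$. By \eqref{eq:third}, the vector $(\mathcal X_f(0),\mathcal X_f'(0),\mathcal X_f''(0))$ differs by $o(1)$ in $L^1$ from
\begin{equation}\label{eq:fd}
\Big(\mathcal X_f(0),\ \frac{\mathcal X_f(h)-\mathcal X_f(-h)}{2h},\ \frac{\mathcal X_f(h)-2\mathcal X_f(0)+\mathcal X_f(-h)}{h^2}\Big).
\end{equation}
Consider a fixed $C_c^\infty$ function of finitely many such vectors. As a function of the values $\mathcal X_f(0)$, $\mathcal X_f(\pm h)$, it has $C^6$ norm $O(h^{-12})=o(N^{\tau/4})$. We apply Proposition \ref{prop:comp} to the path of Section \ref{sec:param} with $\theta\in\{0,\pm h\}$. It shows that the limit law of \eqref{eq:fd} can be computed from the matrices \eqref{eq:ref}. For these, the corrections $O(N^{-1})$ are $o(h^2)$, and by Lemma \ref{lem:pencil} the eigenvalue branches converge uniformly in a complex neighbourhood of $\theta=0$. Hence, jointly for finitely many $f$,
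\[
(\mathcal X_f(0),\mathcal X_f'(0),\mathcal X_f''(0))\overset d\longrightarrow\sum_j\big(f(x_j),\ f'(x_j)x_j',\ f'(x_j)x_j''+f''(x_j)x_j'^2\big),
\]
where $x_j,x_j',x_j''$ refer to the branches of zeros of $\cZ_\beta$ at $\theta=0$.

By Skorokhod's theorem we may assume almost sure convergence for a countable set of test functions $f$. The points $x_j$ are distinct. We can therefore choose this set so that it determines vague convergence and, for each $j$, contains a function that equals $x$ near $x_j$ and vanishes near all other points. It follows that each rescaled eigenvalue converges together with its first two derivatives in $\theta$. Since $\phi_*^2=\pi\Delta/E_c$, these derivatives are
\[
\frac{\lambda_j'(0)}{\sqrt{\Delta E_c/\pi}}\qquad\text{and}\qquad2\pi\,\frac{\lambda_j''(0)}{2E_c}.
\]
So the sum in \eqref{eq:thouless} converges in distribution to the sum in Lemma \ref{lem:curv}. It is bounded by $C\im S_{H(\phi)}(\ii)$, and hence uniformly integrable by Lemma \ref{lem:loop}(ii). Lemma \ref{lem:curv} now gives \eqref{eq:thouless}.\qed

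\subsection{Proof of Theorem \ref{thm:cross}}
By passing to subsequences, we may assume that either $\Lambda\ge N^c$ for some $c>0$, or $\Lambda\le N^{o(1)}$. For $A=H(\phi)$ we have $1-t^{AA^\tp}(0)=2\Lambda/(N\varrho^2)$, so the first case is covered by Lemma \ref{lem:loop}(iii).

In the second case, $1-\sigma+(W|\phi|/L)^2\le N^{-1+o(1)}$. Put $\mu^-:=\sqrt\Lambda/\varrho$. Put $\mu^+:=0$ if $\Lambda_*<\infty$, and $\mu^+:=\mu^-$ otherwise. Let $A(u)$ have parameters $(\phi\cos u,\cos u,\mu\sin u)$. Then $t^{AA}(0)=1$ and
\begin{align*}
1-t^{AA^\tp}(0)&=a_A^2\big(\sigma_{AA}-\sigma_{AA^\tp}\hat s(2\phi\cos u/L)\big)+\frac{2(\mu^-)^2\sin^2u}N\\
&=\frac{2\Lambda}{N\varrho^2}(\cos^2u+\sin^2u)+O(N^{-2+o(1)}),
\end{align*}
and the derivative of the error satisfies the same bound. By Proposition \ref{prop:comp} we may replace $A(0)=H(\phi)$ by
\[
A:=A(\pi/2)=(1-|\mu|^2/N)^{1/2}H_0+N^{-1/2}(\mu^+\Xi_++\mu^-\Xi_-),
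\]
where $H_0:=\sqrt{2/(1+\sigma)}\,(\re H_{xy})_{x,y}$ is a real band matrix. If $\Lambda_*<\infty$, this is the matrix \eqref{eq:ref} for $H_0$, with $\beta=1$ and $\theta=\sqrt\Lambda$. The claim then follows from Lemmas \ref{lem:loop}(iii) and \ref{lem:pencil}.

Let $\Lambda_*=\infty$, put $\theta:=\sqrt{2\Lambda}$, and let $x_j$ be the points of $\Pi_{H_0}$. Passing to a real eigenbasis of $H_0$ commutes with transposition. In this basis
\[
(A-E)/\Delta=\diag(y_j)+\theta\Gamma,\qquad y_j=(1+o(1))x_j+O(\theta^2),
\]
where $\Gamma$ is an independent GUE matrix. The law of this matrix is invariant under conjugation by diagonal unitary matrices, which does not change $S_A$. Averaging over such conjugations replaces each trace $\tr\cG\mathcal B^\tp$ in \eqref{eq:loop} by $\sum_j\cG_{jj}\mathcal B_{jj}$. By Cauchy--Schwarz and Lemma \ref{lem:loop}(ii), (iii), it suffices to show that $\sum_j|\cG_{jj}(w)|^2\to0$ in probability, for each fixed $w$ with $\im w>0$.

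Schur's formula gives
\[
\frac1{\cG_{jj}}=y_j-w+\theta\Gamma_{jj}-\theta^2Q_j,\qquad Q_j:=\sum_{l,l'\ne j}\Gamma_{jl}\cG^{(j)}_{ll'}\Gamma_{l'j},
\]
where $\cG^{(j)}$ is the resolvent of the minor. In particular $\theta^2|\cG_{jj}|\le1/\im Q_j$, and hence
\begin{equation}\label{eq:schur}
(|x_j|+\theta^2)|\cG_{jj}|\le C\Big(1+\frac{1+|\Gamma_{jj}|+|Q_j|}{\im Q_j}\Big).
\end{equation}
Let $\Omega_r$ be the event that $\Pi_A[-r,r]\ge6$ and $|\tr\cG|\le r$. Lemma \ref{lem:loop}(ii) gives $\lim_{r\to\infty}\liminf_N\mathbb P(\Omega_r)=1$. By interlacing, on $\Omega_r$ the minor has at least five eigenvalues in $[-r,r]$, and $|\tr\cG^{(j)}|+\|\cG^{(j)}\|_\HS\le C_r$.

Condition on a minor with these two properties. Then $Q_j$ has a bounded fourth moment. So does $1/\im Q_j$, because $\im Q_j$ dominates $c_r$ times a sum of five independent standard exponential variables. Thus \eqref{eq:schur} gives, for every fixed $y\ge1$ and large $N$,
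\[
\E\Big[\mathbf 1_{\Omega_r}\sum_j|\cG_{jj}|^2\,\Big|\,H_0\Big]\le C_r\sum_j\frac1{x_j^2+\theta^4}\le C_r\frac{\im S_{H_0}(\ii y)}y.
\]
Let $N\to\infty$, then $y\to\infty$ using Lemma \ref{lem:loop}(ii), and finally $r\to\infty$.\qed

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

From Section \ref{sec:main} we use only the definitions and the deterministic Lemma \ref{lem:weights}.

\subsection{Currents}
Let $A,B\in\cF$. A linear matrix $\cJ$ is a \emph{current of type} $(A,B,k)$ if it has two properties. First, it satisfies the assumption of Lemma \ref{lem:cum} with $r_x\lesssim N^{-1/2}$. Second, for every $X\in\cF$ and $V\in\{X,J^X\}$, it satisfies \eqref{eq:symbol} with
\begin{equation}\label{eq:vertex}
|v^V(q)|\lesssim N^{-1/2}\big(\rho_q^{AX}+\rho_{k-q}^{XB}\big)\big(\psi(q)+\psi(k-q)\big).
\end{equation}
By Lemma \ref{lem:rho}(ii), this implies
\begin{equation}\label{eq:small}
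\frac1N\sum_q|v^V(q)|\,\frac{\sqrt N}{\rho_q^{AX}}\,\frac{\sqrt N}{\rho_{k-q}^{XB}}\lesssim\delta.
\end{equation}

\begin{lemma}\label{lem:currents}
Let $\rho=\rho_k^{AB}$. The matrices
\[
\cJ_1:=\frac\rho{\sqrt N}Ae_k,\qquad\cJ_2:=\frac1{\sqrt N\rho}(Ae_k-e_kB)
\]
are currents of type $(A,B,k)$. The matrix $J^A$ is a current of type $(A,A,0)$, with $v^A(0)=0$ and $v^{J^A}(0)=\mathsf j_A/N$.
\end{lemma}

\begin{proof}
The bound on $r_x$ is clear for $\cJ_1$ and $J^A$. For $\cJ_2$, we use $\E(\im H_{xy})^2\le(1-\sigma)s(x-y)$ to get
\[
\|A_{xy}-\me^{\ii k\cdot(x-y)}B_{xy}\|_{L^2}\lesssim\big(N^{-1/2}+\ell_{AB}+\omega(k^{AB})\big)\bar s_{xy}^{1/2}\le\rho\,\bar s_{xy}^{1/2}.
\]
The same holds with $\tilde\xi$ in place of $\xi$.

We turn to \eqref{eq:vertex}. Abbreviate $\rho_1=\rho_q^{AX}$, $\rho_2=\rho_{k-q}^{XB}$ and $\psi_*=\psi(q)+\psi(k-q)$. Let first $V=X$. For $\cJ_1$ the symbol is $N^{-1/2}\rho\,t^{AX}(q)$, and we use $\rho\le\rho_1+\rho_2$. For $J^A$ the symbol is a bounded multiple of $N^{-1/2}W^{-1}\partial_1\hat s(q^{AX})$, and we use the last bound in \eqref{eq:shat}. This symbol vanishes for $X=A$ and $q=0$.

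For $\cJ_2$ put $p_1=q^{AX}$ and $p_2=(q-k)^{BX}=p_1-k^{AB}$. By \eqref{eq:tapprox},
\[
t^{AX}(q)-t^{BX}(q-k)=(1-\ell_{AX}^2)\hat s(p_1)-(1-\ell_{BX}^2)\hat s(p_2)+O(K\psi_*/N).
\]
We need this to be $\lesssim\rho(\rho_1+\rho_2)\psi_*$. The error term obeys this bound by \eqref{eq:rhosym}, and $|\ell_{AX}^2-\ell_{BX}^2|\le\ell_{AB}(\ell_{AX}+\ell_{BX})$. It remains to show that
\[
|\hat s(p_1)-\hat s(p_2)|\le C\omega(k^{AB})\big(\omega(p_1)+\omega(p_2)\big)\psi_*.
\]
If $\omega(k^{AB})=1$, then $\omega(p_1)+\omega(p_2)\ge1$, and we use $|\hat s|\le C\psi$. Otherwise, $p_1$ and $p_2$ are joined modulo $2\pi\Z^d$ by a segment of length $\omega(k^{AB})/W$. On this segment \eqref{eq:shat} gives $|\nabla\hat s|\le CW(\omega(p_1)+\omega(p_2))\psi_*$, which proves the claim.

Now let $V=J^X$. In the formulas for the symbols, this replaces $\hat s$ by $N^{-1/2}W^{-1}\partial_1\hat s$ and removes the terms containing $\mu$. In all three cases we get $|v^V(q)|\lesssim N^{-1}\psi_*$. For $\cJ_2$ this follows from the argument above, using $|\nabla^2\hat s|\le CW^2\psi$ on the segment. Since $\rho_1\ge N^{-1/2}$, we obtain \eqref{eq:vertex}. The value of $v^{J^A}(0)$ follows from the definition of $\mathsf j_A$.
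\end{proof}

\subsection{The moment estimate}

\begin{lemma}\label{lem:moment}
Let $T$ be one of \eqref{eq:T1}--\eqref{eq:T4}, and let $Z:=\chi T$. For every fixed $n\ge3$ we have $\|Z\|_{L^{2n}}\lesssim\delta^{1/12}$, with an exponent of $K$ that does not depend on $n$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:weights}, we have $|Z|\le2$, and the partial derivatives of $Z$ up to order five are $\lesssim1$ for all $\xi$. Put
\[
F:=\chi Z^{n-1}\bar Z^n,\qquad\Psi:=\big(|Z|+K^{C_0}M^{-1/2}\big)^{2n-6}.
\]
For a large constant $C_0$, the function $\Psi$ satisfies the growth condition of Lemma \ref{lem:cum}. Moreover, $F$ and its derivatives up to order five are $\lesssim\Psi$ and vanish outside $\{\Phi\le2\}$. All pointwise bounds below are meant on this set. Write $U\approx U'$ if
\[
|\E(U-U')F|\lesssim\delta^{1/2}\,\E^*\Psi.
\]
It suffices to prove $T\approx0$. Indeed, $\E|Z|^{2n}=\E TF$, and the proof applies equally after any sign change. Hence $\mathsf z:=(\E^*|Z|^{2n})^{1/2n}$ satisfies
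\[
\mathsf z^{2n}\lesssim\delta^{1/2}\big(\mathsf z+K^{C_0}M^{-1/2}\big)^{2n-6}.
\]
Since $M^{-1}\le\delta$, this gives $\mathsf z\lesssim\delta^{1/12}$.

\emph{Step 1: expansion of a current.} Let $\cJ$ be a current of type $(A,B,k)$. Let $Y$ be one of
\[
G\quad(B=A),\qquad\qquad N^{-1/2}\rho_k^{AB}\,G'e_{-k}G,\qquad\qquad G'J^AG\quad(B=A).
\]
The letter in $Y$, if there is one, has weight $\lesssim1$. Lemma \ref{lem:cum}, applied to $FY$, gives
\begin{equation}\label{eq:expand}
\Big|\E F\tr\cJ Y-\E\tilde\E\big[F\tr(\tilde\cJ\,\tilde\partial Y)+\tr(\tilde\cJ Y)\,\tilde\partial F\big]\Big|\lesssim\frac{\sqrt N}M\,\E^*\Psi.
\end{equation}

By the chain rule, $\tilde\partial F$ is a linear combination of the $\tilde\partial T_i$ and $\tilde\partial\bar T_i$, and the moduli of the coefficients have sum $\lesssim\Psi$. As $\nabla T_0=O(N^{-2})$, the term with $T_0$ contributes $\lesssim N^{-3/2}\Psi$. Every other $\tilde\partial T_i$ or $\tilde\partial\bar T_i$ is a sum of at most four terms $\pm\tr(\tilde VU)$. Here $V\in\{X,J^X\}$ for some $X\in\cF$, and $U$ is a product that begins and ends with a resolvent of $X$ and whose letters have weight $\lesssim1$. In the first trace of \eqref{eq:C2}, the letter $e_q$ stands between $A$ and $X$, and $e_{k-q}$ stands between $X$ and $B$. In the second trace the same holds with $X^\tp$ in place of $X$. By Lemma \ref{lem:weights} and \eqref{eq:small},
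\[
\big|\tilde\E\tr(\tilde\cJ Y)\,\tilde\partial F\big|\lesssim\delta\Psi.
\]

Next, $\tilde\partial Y$ is a sum of terms $\pm U\tilde VU'$ with $V\in\{X,J^X\}$ and $X\in\{A,B\}$. The product $U$ runs from $G^B$ to $G^X$, and $U'$ runs from $G^X$ to $G^A$. We use \eqref{eq:C1}. In its last trace, $e_q$ stands between $A$ and $X^\tp$, and $e_{k-q}$ stands between $B^\tp$ and $X$. Since $\rho_{k-q}^{B^\tp X}=\rho_{k-q}^{X^\tp B}$, this part is $\lesssim\delta$ by \eqref{eq:small} for $X^\tp$.

There remains the product of two traces in \eqref{eq:C1}. If one of them contains a single resolvent, we split it as
\[
\tr Ge_q=Nm\mathbf 1_{q=0}+\tr(G-m)e_q,
\]
and likewise for $G'$. By \eqref{eq:weights} and \eqref{eq:small}, the terms without a factor $Nm$ or $Nm'$ sum to $\lesssim\delta$. We conclude that, up to $\approx$, the trace $\tr\cJ Y$ equals the sum of the terms that contain such a factor. In Steps 2--4 we list these terms. We write $t=t^{AB}(k)$ and $\rho=\rho_k^{AB}$, and we use that $|\ul G-m|+|\ul{G'}-m'|\le C\delta$ by \eqref{eq:weights}.

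\emph{Step 2: $T$ is \eqref{eq:T2}.} Take $B=A$, $\cJ=\cJ_1$ and $Y=G$. Since $GA=1+zG$, Step 1 gives
\[
\sqrt N\rho\,(1+zm)\mathbf 1_{k=0}+zT\approx-\sqrt N\rho\,m^2\mathbf 1_{k=0}-(1+t)mT.
\]
The terms with $\mathbf 1_{k=0}$ cancel. Also $|z+m+tm|=|1-tm^2|/|m|\ge c$ by Lemma \ref{lem:rho}(iii). Hence $T\approx0$.

\emph{Step 3: $T$ is \eqref{eq:T3}.} Put $\cL=\ul{Ge_kG'e_{-k}}$ and take $Y=N^{-1/2}\rho\,G'e_{-k}G$. Step 1 gives
\[
\tr\cJ Y\approx-\big(m\,v^A(0)+m'v^B(k)\big)\sqrt N\rho\,\cL.
\]
If $z,z'$ lie in the same half-plane, take $\cJ=\cJ_1$. We get
\[
\rho^2(\ul{G'}+z\cL)\approx-\rho^2(m+tm')\cL,
\]
that is, $(z+m+tm')T\approx0$. The coefficient has modulus $|1-tmm'|/|m|\ge c$, so $T\approx0$.

If $z,z'$ lie in opposite half-planes, take $\cJ=\cJ_2$. Then $v^A(0)=-v^B(k)=(1-t)/(\sqrt N\rho)$, and \eqref{eq:ward} gives
\[
\ul{G'}-\ul G+(z-z')\cL\approx-(1-t)(m-m')\cL.
\]
By \eqref{eq:stab}, this says
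\[
\big(z-z'+(1-t)(m-m')\big)(\cL-\Theta)\approx0.
\]
The coefficient has modulus at least $c\rho^2$, so again $T\approx0$.

\emph{Step 4: $T$ is \eqref{eq:T4}.} Take $\cJ=J^A$ and $Y=G'J^AG$. Since $v^A(0)=0$, only the term in which $\tilde\partial$ acts on $J^A$ contributes. Step 1 gives
\[
\tr(GJ^AG'J^A)\approx\mathsf j_A\big(mm'+m(\ul{G'}-m')+m'(\ul G-m)\big)\approx\mathsf j_A\,mm'.
\]

\emph{Step 5: $T$ is \eqref{eq:T1}.} Apply Lemma \ref{lem:cum} to $\cJ=|x\rangle\langle x|A$ and $FG$. Now $\sum_{x'}r_{x'}\le C$, so the error is $\lesssim M^{-1}\E^*\Psi$. We have $\tr\cJ G=1+zG_{xx}$. The expression $\sum_y\tilde\E\,\tilde A_{xy}\tilde\partial(FG_{yx})$ consists of the term
\[
-FG_{xx}\sum_qt^{AA}(q)\me^{\ii q\cdot x}\,\ul{Ge_{-q}}
\]
and of terms that are $\lesssim\Psi\sum_y\bar s_{xy}|G_{yx}|$. By \eqref{eq:weights} and Lemma \ref{lem:rho}(ii), the sum over $q$ differs from $m$ by $\lesssim\delta$. The Fourier transform of $\bar s$ is $O(\psi)$, and so
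\[
\sum_y\bar s_{xy}|G_{yx}|^2\le\frac CN\sum_q\psi(q)\,|(G^*e_qG)_{xx}|\lesssim\frac1{\sqrt N}\sum_q\frac{\psi(q)}{\rho_q^{AA}}\lesssim\delta.
\]
By Cauchy--Schwarz, $\sum_y\bar s_{xy}|G_{yx}|\lesssim\delta^{1/2}$. Hence $1+(z+m)G_{xx}\approx0$. Multiplying by $-m$ gives $T\approx0$.
\end{proof}

\subsection{Conclusion of the proof}
We have $T_0\le N^{-2}$ with overwhelming probability. On this event all $T_i$ are Lipschitz in $\eta\in[N^{-1+\kappa},N]$, with constant $N^C$. Take a grid of mesh $N^{-C-1}$ in this interval that contains $N$ and the given value of $\eta$.

We have $\delta^{1/12}\le2N^{-\kappa/24}$ and $K=N^{\kappa^2}$. For small $\kappa$, Lemma \ref{lem:moment}, Markov's inequality and a union bound therefore show that, with overwhelming probability,
\begin{equation}\label{eq:grid}
|\chi T_i|\le N^{-\kappa/30}\quad\text{for all $i$ and at all grid points.}
\end{equation}
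We work on the intersection of these two events.

At $\eta=N$, the trivial bound $\|G\|\le1/N$ gives $\max_i|T_i|\le CN^{-1/2}$. Suppose that $\max_i|T_i|\le N^{-\kappa/30}$ at some grid point. At the next one we have $\max_i|T_i|\le2N^{-\kappa/30}$, and hence $\Phi\le C_\kappa N^{2-1/(15\kappa)}\le1/2$. Thus $\chi=1$ there, and \eqref{eq:grid} restores the bound $N^{-\kappa/30}$. The proposition follows by induction along the grid.\qed

\appendix

\section{Proof of Lemma \ref{lem:pencil}}

(i) We drop the index $N$. Expand the determinant over permutations, and write $|\Gamma_{jl}|^2=(|\Gamma_{jl}|^2-1)+1$ in each $2$-cycle. The $2$-cycles in which we choose the term $1$ form a matching, with weight $-\theta^2$ for each pair. Since $\E_\gamma(\ii\theta\gamma)^{2n}=(-\theta^2)^n(2n-1)!!$, we get
\[
\det\big(\diag(x)+\theta\Gamma-w\big)=\sum_I\theta^{|I|}\mathcal D_I\,\E_\gamma\prod_{j\notin I}(x_j-w+\ii\theta\gamma).
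\]
By the definition of $\zeta_I$,
\[
\prod_{j\notin I}(x_j-w)=\me^{b(w-\ii)}\zeta_I(w)\prod_j(x_j-\ii).
\]
Replace $w$ by $w+\theta^2b$, which shifts $\gamma$ by $\ii\theta b$. Shifting the contour of the Gaussian integral back, we find
\[
\det\big(\diag(x)+\theta\Gamma-\theta^2b-w\big)=\me^{b(w-\ii)+\theta^2b^2/2}\prod_j(x_j-\ii)\cdot\cZ^{S_N}(w,\theta).
\]

(ii) Each term of $\mathcal D_I$ is a product of independent centered variables, one for each edge or loop in the undirected graph of the permutation. Two terms are orthogonal unless their graphs agree. A graph determines $I$ and comes from at most $2^{|I|}$ permutations, and each term has second moment at most $2^{|I|}$. Hence the $\mathcal D_I$ are orthogonal, and $\E|\mathcal D_I|^2\le4^{|I|}|I|!$.

Since $b_1=0$, we have $\sum_j|\alpha_j^{(N)}|^2=\im S_N(\ii)\to\im S(\ii)=\sum_j|\alpha_j|^2$. Thus $\alpha^{(N)}\to\alpha$ in $\ell^2$, and each $\zeta_I^{(N)}$ converges locally uniformly to $\zeta_I$. Given $\varepsilon>0$, choose $n_0$ such that $\sum_{j>n_0}|\alpha_j^{(N)}|^2\le\varepsilon$ for all $N$. For $j>n_0$ we use the inequalities $|(1-y)\me^y|\le\me^{|y|^2/2}$ and $|\me^y|\le\me^{1/2+|y|^2/2}$. This gives
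\begin{equation}\label{eq:zetabound}
|\zeta^{(N)}_I(\ii+v)|\le\me^{C_\varepsilon|v|+\varepsilon|v|^2}\,\me^{|I|/2}\prod_{j\in I}|\alpha^{(N)}_j|.
\end{equation}

Let $|w|,|\theta|\le r$, and take $\varepsilon$ small depending on $r$. By \eqref{eq:zetabound}, each term of \eqref{eq:Z} converges as $N\to\infty$, and its second moment is at most
\[
C(4\me r^2)^{|I|}\,|I|!\prod_{j\in I}|\alpha_j^{(N)}|^2.
\]
Put $I'=I\cap(n_0,\infty)$. Then $|I|!\le2^{|I|}n_0!\,|I'|!$, and
\[
\sum_{|I'|=n}n!\prod_{j\in I'}|\alpha^{(N)}_j|^2\le\varepsilon^n.
\]
The part of this sum in which $I'$ contains an index larger than $n_1$ is at most $n\varepsilon^{n-1}\sum_{j>n_1}|\alpha^{(N)}_j|^2$. So the series \eqref{eq:Z} converges in $L^2$, uniformly in $N$ and in $|w|,|\theta|\le r$. Consequently $\cZ^{S_N}\to\cZ^S$ in $L^2$, uniformly on this set. The mean value property of holomorphic functions now gives (ii).

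(iii) We have $\E\cZ^S(w,\theta)=\E_\gamma\zeta_\emptyset(w-\ii\theta\gamma)$. Average this over $w=\ii+\theta\gamma'$, where $\gamma'$ is an independent copy of $\gamma$. By \eqref{eq:zetabound} and the mean value property, the result is $\zeta_\emptyset(\ii)=1$. So there is a $w$ with $\mathbb P(\cZ^S(w,\theta)\ne0)>0$.

As a function of any finite set of entries of $\Gamma$, the variable $\cZ^S(w,\theta)$ is a polynomial whose coefficients depend on the other entries. A nonzero polynomial in Gaussian variables vanishes with probability zero. Hence $\{\cZ^S(w,\theta)=0\}$ is a tail event up to null sets. By Kolmogorov's law it has probability zero.\qed

\section{Proof of Lemma \ref{lem:curv}}\label{app:curv}

We approximate $\mathrm{Sine}_\beta$ by an ensemble for which the law can be computed exactly. Let $\vartheta_1,\dots,\vartheta_n$ be the eigenangles of the COE if $\beta=1$, and of the CUE if $\beta=2$. Put
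\[
t_j:=\tan(\vartheta_j/2),\qquad x_j^{(n)}:=nt_j/\pi,\qquad S^{(n)}(w):=\sum_j(x_j^{(n)}-w)^{-1}.
\]
We use two classical facts \cite{Meh}. The points $x_j^{(n)}$ converge to $\mathrm{Sine}_\beta$, and the power sums $p_l=\sum_j\me^{-\ii l\vartheta_j}$ satisfy $\E|p_l|^2\le2l$ for $l\ge1$. With $\varepsilon=\pi y/n$ and $r=(1-\varepsilon)/(1+\varepsilon)$, we have
\[
S^{(n)}(\ii y)=\frac{\ii\pi}{1+\varepsilon}\Big(1+\frac{1+r}n\sum_{l\ge1}r^{l-1}p_l\Big).
\]
The $p_l$ are orthogonal by rotation invariance, so $\limsup_n\E|S^{(n)}(\ii y)-\ii\pi|^2\le Cy^{-2}$. Hence $S_\beta$ exists, and $S^{(n)}\to S_\beta$ in distribution.

By Skorokhod's theorem, Lemma \ref{lem:pencil} and second-order perturbation theory, the branches of zeros of $\cZ_\beta$ satisfy
\[
x_j'(0)=\Gamma_{jj},\qquad x_j''(0)=\lim_{n\to\infty}2\sum_{l\ne j}\frac{|\Gamma_{jl}|^2}{x_j^{(n)}-x_l^{(n)}}
\]
in probability. Define
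\[
k_j^{(n)}:=\frac{\sum_{l\ne j}|\Gamma_{jl}|^2\cot\frac{\vartheta_j-\vartheta_l}2}{\sum_{l\ne j}|\Gamma_{jl}|^2}.
\]
Since $\cot\frac{\vartheta_j-\vartheta_l}2=\frac{1+t_j^2}{t_j-t_l}-t_j$, the law of large numbers gives $k_j^{(n)}\to x_j''(0)/(2\pi)$ in probability. The number of points in a bounded interval is bounded in $L^2$, and the $x_j^{(n)}$ have intensity $(1+\pi^2x^2/n^2)^{-1}$. Moreover, $\Gamma_{jj}$ has the law of $\mathsf v_\beta$ and is independent of the angles and of $k_j^{(n)}$. It therefore suffices to show that, with exchangeable labels and conditionally on $\vartheta_n$, the variable $k_n^{(n)}$ has exactly the law of $\mathsf k_\beta$.

Given $\vartheta_n$, the variables $y_l=\cot\frac{\vartheta_n-\vartheta_l}2$, $l<n$, have density proportional to
\[
\prod_{l<l'}|y_l-y_{l'}|^\beta\prod_l(1+y_l^2)^{-a},\qquad a=1+\frac{\beta(n-1)}2.
\]
They are thus the eigenvalues of a real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrix $Y$ of size $n-1$, with density proportional to $\det(1+Y^2)^{-a}$. By rotation invariance, $k_n^{(n)}$ has the law of $Y_{11}$.

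We now use Hua's recursion \cite{Hua}. Let $Y'$ be the upper left minor of $Y$, and let $(v,y)$ be the last column of $Y$. Then
\[
\det(1+Y^2)=\det(1+Y'^2)\,\big|y+\ii-v^*(Y'+\ii)^{-1}v\big|^2.
\]
Integrating the density over $y$ leaves a constant times
\[
\det(1+Y'^2)^{-a}\big(1+v^*(1+Y'^2)^{-1}v\big)^{1-2a}.
\]
Integrating over $v$ then leaves a constant times $\det(1+Y'^2)^{-a+\beta/2}$. After $n-2$ such steps, we find that $Y_{11}$ has density proportional to $(1+k^2)^{-1-\beta/2}$.\qed

{\small
\begin{thebibliography}{99}
\bibitem{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, \emph{Scaling theory of localization: absence of quantum diffusion in two dimensions}, Phys. Rev. Lett. 42 (1979).
\bibitem{AM} E. Akkermans and G. Montambaux, \emph{Conductance and statistical properties of metallic spectra}, Phys. Rev. Lett. 68 (1992).
\bibitem{AIE} A. Altland, S. Iida and K. B. Efetov, \emph{The crossover between orthogonal and unitary symmetry in small disordered systems: a supersymmetry approach}, J. Phys. A 26 (1993).
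\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{BHMM} D. Braun, E. Hofstetter, A. MacKinnon and G. Montambaux, \emph{Level curvatures and conductances: a numerical study of the Thouless relation}, Phys. Rev. B 55 (1997), arXiv:cond-mat/9611059.
\bibitem{Cam} C. Campbell, \emph{Counting fluctuations in the GOE--GUE crossover}, arXiv:2611.29135.
\bibitem{CNN} R. Chhaibi, J. Najnudel and A. Nikeghbali, \emph{The circular unitary ensemble and the Riemann zeta function: the microscopic landscape and a new approach to ratios}, Invent. Math. 207 (2017).
\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, \emph{Eigenstate thermalization hypothesis for Wigner matrices}, Comm. Math. Phys. 388 (2021).
\bibitem{Dro} R. Drogin, \emph{Localization of one-dimensional random band matrices}, arXiv:2508.05802.
\bibitem{DYYY} S. Dubova, K. Yang, H.-T. Yau and J. Yin, \emph{Delocalization of two-dimensional random band matrices}, arXiv:2503.07606.
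\bibitem{DM} N. Dupuis and G. Montambaux, \emph{Aharonov--Bohm flux and statistics of energy levels in metals}, Phys. Rev. B 43 (1991).
\bibitem{ET} J. T. Edwards and D. J. Thouless, \emph{Numerical studies of localization in disordered systems}, J. Phys. C 5 (1972).
\bibitem{EZ} B. Eisley and A. Zhang, \emph{Universality of the Mehta--Pandey ensembles}, arXiv:2612.06497.
\bibitem{EK} L. Erd\H{o}s and A. Knowles, \emph{The Altshuler--Shklovskii formulas for random band matrices II: the general case}, Ann. Henri Poincar\'e 16 (2015).
\bibitem{ER} L. Erd\H{o}s and V. Riabov, \emph{The zigzag strategy for random band matrices}, arXiv:2506.06441.
\bibitem{FZ} J. Fan and G. Zou, \emph{Poisson statistics of one-dimensional random band matrices}, arXiv:2609.23389.
\bibitem{FS} Y. V. Fyodorov and H.-J. Sommers, \emph{``Level curvature'' distribution for diffusive Aharonov--Bohm systems: analytical results}, Phys. Rev. E 51 (1995), arXiv:cond-mat/9412108.
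\bibitem{He} Y. He, \emph{Mesoscopic linear statistics of Wigner matrices of mixed symmetry class}, J. Stat. Phys. 175 (2019).
\bibitem{HM} Y. He and M. Marcozzi, \emph{Diffusion profile for random band matrices: a short proof}, J. Stat. Phys. 177 (2019).
\bibitem{Hua} L. K. Hua, \emph{Harmonic analysis of functions of several complex variables in the classical domains}, Amer. Math. Soc., 1963.
\bibitem{KKP} A. M. Khorunzhy, B. A. Khoruzhenko and L. A. Pastur, \emph{Asymptotic properties of large random matrices with independent entries}, J. Math. Phys. 37 (1996).
\bibitem{Meh} M. L. Mehta, \emph{Random matrices}, third edition, Elsevier, 2004.
\bibitem{vO} F. von Oppen, \emph{Exact distributions of eigenvalue curvatures for time-reversal-invariant chaotic systems}, Phys. Rev. E 51 (1995); see also Phys. Rev. Lett. 73 (1994).
\bibitem{PM} A. Pandey and M. L. Mehta, \emph{Gaussian ensembles of random Hermitian matrices intermediate between orthogonal and unitary ones}, Comm. Math. Phys. 87 (1983).
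\bibitem{SA} B. D. Simons and B. L. Altshuler, \emph{Universalities in the spectra of disordered and chaotic systems}, Phys. Rev. B 48 (1993).
\bibitem{VV} B. Valk\'o and B. Vir\'ag, \emph{The many faces of the stochastic zeta function}, Geom. Funct. Anal. 32 (2022).
\bibitem{YYY} F. Yang, H.-T. Yau and J. Yin, \emph{Delocalization and quantum diffusion of random band matrices in high dimensions I: self-energy renormalization}, arXiv:2104.12048.
\bibitem{YY} H.-T. Yau and J. Yin, \emph{Delocalization of one-dimensional random band matrices}, arXiv:2501.01718.
\bibitem{ZD} J. Zakrzewski and D. Delande, \emph{Parametric motion of energy levels in quantum chaotic systems. I. Curvature distributions}, Phys. Rev. E 47 (1993).
\end{thebibliography}
}
\end{document}
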